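\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\nn}{\mathbf n}
\newcommand{\ff}{\mathbf f}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Hyp}[1]{{\bf (#1)}}
\newcommand{\fin}{\hfill$\blacksquare$\par\medskip}
\title{\bf Singular Drifts and Fractional Diffusion:\\ Finite Time Blow-up without Forcing}
\author{Claude}
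\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study transport equations with fractional diffusion in which a divergence free drift is obtained from the solution through singular integrals. In the plane we prove that, for every drift whose symbol is real analytic and not odd, and for every sufficiently small order of the diffusion, some initial datum in the Schwartz class produces a singularity in finite time. There is no external force and no boundary. The result covers the porous media equation with such a super-critical diffusion, in every dimension $n\ge2$, as well as arbitrarily small perturbations of the surface quasi-geostrophic drift.
\end{abstract}

\section{Introduction}

Let $n\ge2$ and $\Lambda^\alpha=(-\Delta)^{\alpha/2}$. This article is about the Cauchy problem
\begin{equation}\label{Eq}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta+\Lambda^\alpha\theta=0,\qquad u=\K\theta,\qquad \operatorname{div}u=0,\\[1mm]
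\theta(0,x)=\theta_0(x),\qquad x\in\R^n,
\end{cases}
\end{equation}
where $\theta$ is real and $\K$ is a vector of Calder\'on--Zygmund operators of convolution type, with symbol $m$. Two examples come from fluid mechanics. In the incompressible porous media equation (IPM) the drift obeys Darcy's law $u=-\nabla\pi-\theta e_n$, and the symbol
$$m_{\rm IPM}(\xi)=-e_n+\xi_n\,\xi/|\xi|^2$$
is even. In the surface quasi-geostrophic equation (SQG) we have $n=2$, and the symbol $m_{\rm SQG}(\xi)=i\xi^\perp/|\xi|$ is odd.

The maximum principle and the scaling of \eqref{Eq} single out the value $\alpha=1$. In the \emph{sub-critical} range, Chamorro and Menozzi \cite{CM} obtain H\"older continuity from Lebesgue data for $\alpha=1+\varepsilon$, using only boundedness properties of $\K$, and they point out that their argument stops short of $\alpha\le 1$. In the \emph{critical} case $\alpha=1$ smooth solutions are global \cite{CV,KNV}, and for SQG this survives a logarithmic weakening of the diffusion \cite{DKSV}. In the \emph{super-critical} range $\alpha<1$ one has local existence, global existence for small data, and conditional regularity: see \cite{CW} for SQG and \cite{CCGO} for IPM. The counterexamples of \cite{SVZ} show that a super-critical drift can destroy regularity, but there the drift is prescribed. The question that concerns us is the nonlinear one.

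\medskip
\emph{For $0<\alpha<1$ and a given singular drift, such as Darcy's law, can a smooth solution of \eqref{Eq} become singular in finite time?}
\medskip

There has been rapid progress on neighbouring problems. C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} constructed singularities for the inviscid IPM equation with a source, through a cascade of oscillating layers, each of which amplifies the next. The source was made smooth in space and time in \cite{ABC}. After the unforced Euler construction \cite{OE}, Zheng \cite{Zh} and Dai \cite{Dai} removed the source for inviscid IPM on $\mathbb T^2$. With dissipation, singularities were obtained for the hypodissipative \cite{CMZZ} and the classical \cite{ON} Navier--Stokes equations. Each of these results either has a force or has no diffusion.

Our goal is to treat \eqref{Eq} itself, with diffusion and without force, and for a whole class of drifts. We answer the question positively for $0<\alpha\le\alpha_0$, where $\alpha_0$ depends only on the dimension. When $n=2$, we only ask the symbol to be analytic and not odd. The same distinction between odd and non-odd symbols is known from the theory of weak solutions \cite{IV}.

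The cascade of layers is the idea of \cite{CMZ}. The plan of iterating on exact solutions, with each new wave already present in the initial datum, is that of \cite{OE,Zh,Dai}. Diffusion adds the following difficulty. A wave of frequency $\lambda$ loses a factor of about $\exp(-\lambda^\alpha)$ while it waits for its turn. The previous layer must amplify it by more than the inverse of this factor, and it may amplify the errors just as much. The dangerous errors are the non-oscillating ones, which the wave creates by interacting with itself. In \cite{OE,Dai} the preparation of the data is controlled by a one-sided bound on the Hessian of the pressure. A general drift has no pressure, and we proceed differently. We keep the non-oscillating errors analytic \emph{along the fronts} of the previous layer, on a scale much larger than its wavelength. Such perturbations hardly feel the instability of that layer. This is expressed by the estimate \Hyp{H2} below, which reproduces itself from one layer to the next and allows us to solve every partial differential equation forward in time. The second new ingredient is a choice of directions and phases that works for all non-odd symbols.

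\section{Assumptions and Main Results}

We work under the following hypotheses.
\begin{itemize}
\item[\Hyp{A}] {\bf The diffusion.} We have $0<\alpha\le\alpha_0$, where $\alpha_0=\alpha_0(n)>0$ is fixed in \eqref{Param}.
\item[\Hyp{B}] {\bf The drift.} We have $\widehat{\K\theta}=m\widehat\theta$, where $m:\R^n\setminus\{0\}\to\mathbb C^n$ is real analytic and homogeneous of degree $0$, with $m(-\xi)=\overline{m(\xi)}$ and $\xi\cdot m(\xi)=0$.
\item[\Hyp{C}] {\bf Non-oddness.} There is a two-dimensional subspace $\Pi\subset\R^n$ on which $m$ is not odd. Moreover $m(\mathfrak s\xi)=\mathfrak s\,m(\xi)$, where $\mathfrak s$ is the identity on $\Pi$ and minus the identity on $\Pi^\perp$.
\end{itemize}
For $n=2$, hypothesis \Hyp{C} only says that $m$ is not odd. A solution is called \emph{smooth} on a time interval if it is continuous there with values in $H^\infty=\bigcap_lH^l(\R^n)$. Smooth solutions are unique, by the $L^2$ estimate for a difference.

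\begin{Theorem}[Blow-up]\label{Main}
For every $n\ge2$ there exist $\alpha_0>0$ and $\gamma<1$, depending only on $n$, with the following property. Assume \Hyp{A}, \Hyp{B}, \Hyp{C} and let $\varepsilon>0$. Then there are $\theta_0\in\mathcal S(\R^n)$ and $0<T_*<\varepsilon$ such that \eqref{Eq} has a smooth solution on $[0,T_*)$ which satisfies
$$\sup_{0\le t<T_*}\|\theta(t)\|_{\mathcal C^{1/2}}\le\varepsilon\qquad\text{and}\qquad\limsup_{t\to T_*}\|\theta(t)\|_{\mathcal C^\gamma}=+\infty .$$
In particular $\nabla\theta$ is unbounded, and the solution has no smooth continuation to the time $T_*$.
\end{Theorem}

Taking for $\Pi$ the plane spanned by $e_1$ and $e_n$, we get the following cases.

\begin{Corollary}
Let $0<\alpha\le\alpha_0$. Global regularity from Schwartz data fails for the unforced porous media equation with diffusion $\Lambda^\alpha$ in $\R^n$, for every $n\ge2$. In $\R^2$ it also fails for the drift with symbol $m_{\rm SQG}+\delta\,m_{\rm IPM}$, for every real $\delta\ne0$.
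\end{Corollary}

\begin{Remark}
By scaling, $\Lambda^\alpha$ may be multiplied by any positive constant. The diffusion may also be deleted throughout the proof, so Theorem \ref{Main} holds for the inviscid equation as well.
\end{Remark}

Let us also say what is not proved. The number $\alpha_0$ is very small, and we do not reach the rest of the super-critical range. Odd symbols, and hence SQG itself, are not covered. Our solutions lose their differentiability but remain H\"older continuous of order $1/2$.

The proof has two parts. Sections \ref{SecPrelim} and \ref{SecWave} show how to add a wave packet to an exact solution so that the result is an exact solution of the same kind (Theorem \ref{Insert}). Section \ref{SecProof} chooses the packets, which is a problem about ordinary differential equations, and passes to the limit. The estimates for the nonlocal operators are proved in Appendix \ref{App}.

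\section{Preliminary estimates}\label{SecPrelim}

Two large numbers $q$ and $Q$, depending only on $n$, will be fixed in this order. Let $G$ be large in terms of $n,m,q,Q$. We set
\begin{equation}\label{Param}
\alpha_0=\frac1{2Q^3},\qquad \mu=G^Q,\qquad\lambda=\mu^Q,\qquad M=G^{1/40},\qquad\varrho=G^{-q},\qquad r=\varrho/\mu .
\end{equation}
The last layer already built will have gradient $G$ and frequency $\mu$. The next one will have gradient $\mu$ and frequency $\lambda$.

A letter $C$ \emph{in an exponent} denotes a constant that depends only on $n$, and so not on $q$ or $Q$. The other constants $c,C$ may also depend on $m$. By taking $Q$ large we may therefore use
$$G^C\varrho^{-1}\le\mu^{1/200}\qquad\text{and}\qquad\mu^C\le\lambda^{1/200}$$
for the finitely many exponents that occur. Hypothesis \Hyp{A} gives $\lambda^{2Q\alpha}\le G$. The notation $o(1)$ refers to $G\to+\infty$.

\subsection{Lagrangian variables}

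Let $\theta$ be a smooth solution on $[0,T]$ and let $X(t,y)$ be the flow of $u$. We write
$$F=\nabla_yX,\qquad P=(\nabla\theta)\circ X,\qquad A=(\nabla u)\circ X,$$
so that $\partial_tF=AF$ and $\det F=1$. When the variable $y$ is omitted, as in $F(t),P(t),A(t)$, it is equal to $0$. For a Fourier multiplier $\cK$ we put $\cK_Xh=(\cK(h\circ X^{-1}))\circ X$. The function $\theta+f\circ X^{-1}$ solves the equation in \eqref{Eq} if and only if
\begin{equation}\label{Pert}
\partial_tf+\cA f+Vf\cdot\nabla f=0,\qquad\text{where}\quad\cA=\Lambda^\alpha_X+P\cdot\K_X,\quad V=F^{-1}\K_X .
\end{equation}
The field $Vf$ is divergence free in $y$. For a unit vector $e$ we set $|\zeta|_e=|\zeta|+\mu|e\cdot\zeta|$, and we denote by $\nabla'$ the gradient in the directions orthogonal to $e$.

\begin{Definition}\label{Level}
Let $0<T\le1$ and let $e\in\Pi$ be a unit vector. A smooth solution on $[0,T]$ with $\theta\circ\mathfrak s=\theta$ is \emph{of level $G$}, with direction $e$, if the following two conditions hold.
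\begin{itemize}
\item[\Hyp{H1}] \emph{Analyticity condition.} For $0\le t\le T$, the functions $F,F^{-1},P,A$ extend holomorphically to the tube $\{|\im y|_e<G^{-2}\}$, where they are bounded by $G^n$.
\item[\Hyp{H2}] \emph{Stability condition.} For every $h\in\mathcal C^1([0,T],H^\infty)$ with $h(0)=0$,
$$\|h(t)\|_{L^2}\le2G\int_0^te^{M(t-t')}\Big(\|\partial_th+\cA h\|_{L^2}+\mu^{-1/2}\|\nabla'h\|_{L^2}\Big)(t')\,dt' .$$
\end{itemize}
\end{Definition}

The zero solution has every level, and the level is preserved when $T$ is decreased. The point of \Hyp{H2} is that $M$ is much smaller than $G$. It should be compared with the plain energy estimate
\begin{equation}\label{Crude}
\frac d{dt}\|h\|_{L^2}\le G^{n+1}\|h\|_{L^2}+\|\partial_th+\cA h\|_{L^2}.
\end{equation}

\subsection{Analytic norms}

Fix a solution of level $G$. We use majorant norms of Cauchy--Kovalevskaya type. See \cite{KTVZ} for their use in a hydrostatic problem, and \cite{CKV} for directional analyticity in Lagrangian variables. Define the normalized variable
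$$\bar y=\varrho^{-1}\big(y-(e\cdot y)e\big)+r^{-1}(e\cdot y)e .$$
Then $|y|_e\le2\varrho|\bar y|$ and $|\bar y|\le|y|/r$. We consider functions of $y$ and of an angle $s\in\R/2\pi\mathbb Z$. The symbol $\partial^\beta$ denotes derivatives with respect to $(\bar y,s)$, and $\|\cdot\|$ is the norm of $L^2(d\bar y\,ds)$. For $0\le t\le1$ let
$$\omega_t(y)=e^{(2-t)|\bar y|},\qquad w_l(t)=\frac{l!\,e^{(l+1)t}}{(l+1)^{n+4}},\qquad\text{so that}\qquad\int_0^t(l+1)w_l\,dt'\le w_l(t).$$
For $\omega\in\{1,\omega_t\}$ and $i\in\{0,1\}$ we set
$$[h]_{i,\omega}=\sup_\beta\frac{\|\omega\,\partial^\beta h\|}{(|\beta|+1)^i\,w_{|\beta|}(t)},\qquad[h]_i=[h]_{i,1}.$$

Let $\mathcal D=\{\zeta\in\mathbb C^n:|\zeta|_e<G^{-2n-3}\}$. For an operator $\cB$ that commutes with $\partial_s$, and for real $\zeta$, let $\cB^\zeta h=\big(\cB[h(\cdot-\zeta)]\big)(\cdot+\zeta)$, where the translations act on $y$. We say that $\cB$ is \emph{$\omega$-analytic of size $K$} if $\zeta\mapsto\cB^\zeta$ extends holomorphically to $\mathcal D$ with
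$$\|\omega\,\cB^\zeta h\|\le K\sum_{|\beta|\le1}\|\omega\,\partial^\beta h\| .$$
By \Hyp{H1}, multiplying $\cB$ on the left by $F^{-1}$ or by $P$ costs a factor $G^n$ in the size.

\begin{Lemma}\label{Norms}
Let $q\ge2n+4$, $\omega\in\{1,\omega_t\}$ and $l=|\beta|$.
\begin{itemize}
\item[1)] We have $[\partial^\beta h]_{1,\omega}\le C[h]_{0,\omega}$ if $l\le1$. For all $l$,
\begin{equation}\label{Sup}
\|\omega\,\partial^\beta h\|_{L^\infty}\le C\,l!\,(l+1)^{-3}e^{lt}\,[h]_{1,\omega}.
\end{equation}
Moreover $[hh']_{1,\omega}\le C[h]_1[h']_{1,\omega}$.
\item[2)] If $\cB$ is $\omega$-analytic of size $K$, then $[\cB h]_{1,\omega}\le CK[h]_{0,\omega}$ and
\begin{equation}\label{Comm}
\|\omega(\partial^\beta\cB-\cB\partial^\beta)h\|\le KG^C\varrho\,(l+1)w_l\,\max_{|\beta'|\le l}\frac{\|\omega\,\partial^{\beta'}h\|}{w_{|\beta'|}} .
\end{equation}
\end{itemize}
\end{Lemma}
{\bf Proof.} The first claim follows from $w_{l+1}\le C(l+1)w_l$. The weight $\omega$ varies by a bounded factor on unit balls in $\bar y$, so the embedding $H^n\subset L^\infty$ in dimension $n+1$ gives \eqref{Sup}. For the product we apply the Leibniz rule and use \eqref{Sup} on the factor that carries fewer derivatives. We conclude with
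$$\sum_{k\le l/2}\binom lk\frac{k!}{(k+1)^3}\,\frac{(l-k)!}{(l-k+1)^{n+3}}\le\frac{C\,l!}{(l+1)^{n+3}} .$$
In the normalized variable, $\mathcal D$ contains a polydisc of radius $1/\eta$, with $\eta=CG^{2n+3}\varrho\le1/2$. By the Leibniz rule and Cauchy's inequalities, the left side of \eqref{Comm} is bounded by the maximum on the right multiplied by
$$CK\sum_{k=1}^l\binom lk k!\,\eta^k(l-k+1)w_{l-k}\le CK(l+1)w_l\sum_{k\ge1}\eta^k(k+1)^{n+3}.$$
This proves \eqref{Comm}. Adding the term $\cB\partial^\beta h$ gives the bound for $[\cB h]_{1,\omega}$.\fin

We now describe how the nonlocal operators act on oscillations. Let $e^+\in\Pi$ be a unit vector and put
$$\Phi(y)=\lambda\,e^+\cdot y,\qquad\xi(t,y)=F(t,y)^{-T}e^+ .$$

\begin{Lemma}[The nonlocal operators]\label{Oper}
Let $\cK$ be $\K$ or $\Lambda^\alpha$, and denote its symbol by $\widehat\cK$.
\begin{itemize}
\item[1)] The operator $\cK_X$ is $1$-analytic of size $G^C$.
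\item[2)] There are linear operators $\cK_0,\cK_1,\cK_2$, preserving real functions and continuous in time, such that every $\tilde h=\sum_{j\ne0}h_j(y)e^{ijs}$ with $[\tilde h]_{0,\omega_t}<+\infty$ satisfies
$$\cK_X\big(\tilde h|_{s=\Phi}\big)=\big(\cK_0\tilde h+\cK_1\tilde h\big)\big|_{s=\Phi}+\cK_2\tilde h .$$
The operator $\cK_0\tilde h=\sum_{j\neq0}\widehat\cK(j\lambda\xi)h_je^{ijs}$ is $\omega_t$-analytic of size $G^C$, and $\cK_1$ is $\omega_t$-analytic of size $\lambda^{-1/5}$. The function $\cK_2\tilde h$ does not depend on $s$, and its translates extend holomorphically to $\mathcal D$ with
$$\sup_{\zeta\in\mathcal D}\|(\cK_2\tilde h)(\cdot+\zeta)\|\le\lambda^{-1}[\tilde h]_{0,\omega_t}.$$
\end{itemize}
\end{Lemma}
The proof uses only \Hyp{H1} and is given in Appendix \ref{App}.

\section{Adding a wave to an exact solution}\label{SecWave}

\begin{Definition}
Let $\theta$ be of level $G$ on $[0,T]$. A \emph{wave} is a pair $(e^+,z)$, where $e^+\in\Pi$ is a unit vector and $z$ is a nonzero complex solution of
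\begin{equation}\label{Amp}
\dot z=-\big(m(\xi(t))\cdot P(t)+\lambda^\alpha|\xi(t)|^\alpha\big)z,\qquad\xi(t)=F(t)^{-T}e^+ .
\end{equation}
It is \emph{admissible} if $|z(t)|\le G^{2n}\mu\,e^{-M(T-t)}$ on $[0,T]$.
\end{Definition}

Objects attached to the new solution carry a superscript $+$.

\begin{Theorem}[Insertion of a wave]\label{Insert}
Let $\theta$ be of level $G$ on $[0,T]$ and let $(e^+,z)$ be an admissible wave. Then the initial datum
\begin{equation}\label{Datum}
\theta^+(0,y)=\theta(0,y)+\lambda^{-1}e^{-|\bar y|^2}\im\big(z(0)e^{i\Phi(y)}\big)
\end{equation}
generates a solution $\theta^+$ of level $\mu$ on $[0,T]$, with direction $e^+$. For $0\le t\le T$ we have
\begin{equation}\label{Centre}
\big|P^+(t)-P(t)-\re(z)\,\xi\big|+\big|A^+(t)-A(t)-\re\big(z\,m(\xi)\big)\otimes\xi\big|\le\lambda^{-1/12},
\end{equation}
where $z=z(t)$ and $\xi=\xi(t)$. The difference $\vartheta=\theta^+-\theta$ satisfies, for every $l\ge0$,
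\begin{equation}\label{Incr}
\|\vartheta(t)\|_{\mathcal C^{1/2}}\le\lambda^{-1/4},\quad\|\vartheta(t)\|_{W^{1,\infty}}\le G^C|z(t)|+\lambda^{-1},\quad\|\vartheta(t)\|_{H^l}\le C_l\lambda^{2l}e^{-M(T-t)} .
\end{equation}
\end{Theorem}

We construct $\theta^+$ in Section \ref{SecLift}. The two conditions of Definition \ref{Level} are checked in Sections \ref{SecH1} and \ref{SecH2}.

\subsection{The lifted equation}\label{SecLift}

We look for a solution of \eqref{Pert} of the form $f=\ff|_{s=\Phi}$. Here $\ff=\bar f(t,y)+\tilde f(t,y,s)$, where the bar denotes the mean in $s$ and the tilde the oscillating part. Put $\cA_i=\Lambda_i^\alpha+P\cdot\K_i$ for $i=0,1,2$, and
$$\mathbf v[\ff]=\bar v+\tilde v,\qquad\bar v=F^{-1}(\K_X\bar f+\K_2\tilde f),\qquad\tilde v=F^{-1}(\K_0+\K_1)\tilde f .$$
By Lemma \ref{Oper}, we have $Vf=\mathbf v[\ff]|_{s=\Phi}$, and \eqref{Pert} holds exactly as soon as
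\begin{equation}\label{Lift}
\partial_t\ff+\cA\bar f+\cA_0\tilde f=-\cA_1\tilde f-\cA_2\tilde f-B(\ff,\ff),\qquad B(\ff,\mathbf h)=\mathbf v[\ff]\cdot(\nabla_y+\lambda e^+\partial_s)\mathbf h .
\end{equation}
We measure the two parts of $\ff$ against the weights
$$a(t)=|z(t)|/\lambda,\qquad\bar a(t)=\lambda^{-11/10}e^{-M(T-t)}.$$
Admissibility gives
\begin{equation}\label{Weights}
a\le G^{2n}\mu/\lambda,\qquad a\le\mu^2\lambda^{1/10}\,\bar a .
\end{equation}
For $i=0,1$ we use the Banach space of real functions, continuous in time with values in $H^\infty$, for which
$$\tn{\ff}_i=\sup_{0\le t\le T}\frac{[\bar f(t)]_i}{\bar a(t)}+\sup_{0\le t\le T}\frac{[\tilde f(t)]_{i,\omega_t}}{a(t)}<+\infty .$$

\begin{Lemma}[The linear problem]\label{Linear}
The solution of $\partial_t\mathbf h+\cA\bar h+\cA_0\tilde h=\mathbf g$ with $\bar h(0)=0$ satisfies
$$\tn{\mathbf h}_0\le C\,[\tilde h(0)]_{0,\omega_0}/a(0)+G^C\tn{\mathbf g}_1 .$$
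\end{Lemma}
{\bf Proof.} The equations for $\tilde h$ and $\bar h$ are decoupled.

\emph{The oscillating part.} On the mode $e^{ijs}$ the operator $\cA_0$ is the multiplication by $\Gamma_j(t,y)=m(j\xi)\cdot P+|j\lambda\xi|^\alpha$. Since $\re m$ is even, we have $\re\Gamma_j\ge\re\Gamma_1$. Condition \Hyp{H1} and Cauchy's inequalities give
$$|\Gamma_1(t,y)-\Gamma_1(t,0)|\le G^C|y|_e\le 2G^C\varrho|\bar y|\le|\bar y|$$
if $q$ is large. As $\re\Gamma_1(t,0)=-\dot a/a$, we obtain for $t'\le t$
$$\omega_t(y)\Big|\exp\Big(-\int_{t'}^t\Gamma_j(t'',y)\,dt''\Big)\Big|\le\omega_{t'}(y)\,\frac{a(t)}{a(t')} .$$
Let $x_L$ be the supremum of $\|\omega_t\partial^\beta\tilde h\|/(a\,w_{|\beta|})$ over $t\le T$ and $|\beta|\le L$. It is finite, by the explicit formula for each mode. Apply Duhamel's formula to $\partial^\beta\tilde h$, treat the commutator \eqref{Comm} as a source, and use $\int_0^t(l+1)w_l\le w_l(t)$. This gives
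$$x_L\le[\tilde h(0)]_{0,\omega_0}/a(0)+\tn{\mathbf g}_1+G^C\varrho\,x_L,$$
and the last term is absorbed if $q$ is large.

\emph{The mean part.} In Eulerian variables this is a linear transport-diffusion equation with smooth coefficients and a term of order zero. It therefore has a solution with values in $H^\infty$. Let now $x_l$ be the supremum of $\|\partial^\beta\bar h\|/(\bar a\,w_l)$ over $t\le T$ and $|\beta|=l$. Fix $L\ge4G^{n+1}$ and put $x=\max_{l\le L}x_l$. For $l<L$ we apply \Hyp{H2} to $\partial^\beta\bar h$. Since $e^{M(t-t')}\bar a(t')=\bar a(t)$ and $|\nabla'h|\le\varrho^{-1}|\nabla_{\bar y}h|$, we find
$$x_l\le2G\big(\tn{\mathbf g}_1+G^C\varrho\,x+C\mu^{-1/2}\varrho^{-1}x\big).$$
For $l=L$ we use \eqref{Crude} instead. Since $\bar a$ is increasing, this gives
$$x_L\le\tn{\mathbf g}_1+G^C\varrho\,x+\frac{G^{n+1}}{L+1}\,x .$$
We now fix $q\ge 2n+4$ so large that $G^C\varrho\le G^{-2}$ for all the exponents met in this proof. Then $x\le4G\tn{\mathbf g}_1$, uniformly in $L$.\fin

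\begin{Lemma}[The error terms]\label{Errors}
We have
$$\tn{\cA_1\tilde f+\cA_2\tilde f}_1\le G^C\lambda^{-1/5}\tn{\ff}_0,\qquad\tn{B(\ff,\mathbf h)}_1\le\mu^C\lambda^{-1/10}\tn{\ff}_0\tn{\mathbf h}_0 .$$
\end{Lemma}
{\bf Proof.} We may assume $\tn{\ff}_0=\tn{\mathbf h}_0=1$. Lemmas \ref{Norms} and \ref{Oper} give $[\cA_1\tilde f]_{1,\omega_t}\le G^C\lambda^{-1/5}a$. Cauchy's inequalities give $[\cA_2\tilde f]_1\le G^C\lambda^{-1}a\le\lambda^{-1/2}\bar a$. This proves the first bound. In the same way,
\begin{equation}\label{Vel}
[\bar v]_1\le G^C\bar a,\qquad[\tilde v]_{1,\omega_t}\le G^Ca,\qquad[e^+\cdot\tilde v]_{1,\omega_t}\le G^C\lambda^{-1/5}a .
\end{equation}
The gain in the last bound is due to incompressibility. Indeed $e^+\cdot F^{-1}m(j\xi)=\xi\cdot m(j\xi)=0$, so $\K_0$ does not contribute to $e^+\cdot\tilde v$.

The gradient $\nabla_y$ costs one normalized derivative and a factor $1/r\le\mu^2$. The product estimate of Lemma \ref{Norms} thus yields
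\begin{align*}
[\bar v\cdot\nabla_y\bar h]_1&\le\mu^3\bar a^2,&[\bar v\cdot(\nabla_y+\lambda e^+\partial_s)\tilde h]_{1,\omega_t}&\le G^C\lambda\,\bar a\,a,\\
[\tilde v\cdot\nabla_y\bar h]_{1,\omega_t}&\le\mu^3\bar a\,a,&[\tilde v\cdot(\nabla_y+\lambda e^+\partial_s)\tilde h]_{1,\omega_t}&\le G^C\lambda^{4/5}a^2 .
\end{align*}
The term $\bar v\cdot\nabla_y\bar h$ does not depend on $s$, and its norm is at most $\mu^3\lambda^{-1}\bar a$. The two mixed terms have zero mean in $s$, and their norms are at most $G^C\lambda^{-1/10}a$. The remaining term has both a mean and an oscillating part. By \eqref{Weights} its norm is at most $\mu^2\lambda^{-1/5}a$, which is in turn at most $\mu^4\lambda^{-1/10}\bar a$.\fin

The homogeneous linear problem with the datum prescribed by \eqref{Datum} has the solution
$$\ff^0(t,y,s)=\lambda^{-1}e^{-|\bar y|^2}\im\Big(z(0)\,e^{is}\exp\Big(-\int_0^t\Gamma_1(t',y)\,dt'\Big)\Big).$$
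The Gaussian is entire and decays faster than any exponential on horizontal strips. Cauchy's inequalities and Lemma \ref{Linear} therefore give $\tn{\ff^0}_0\le C$. By Lemmas \ref{Linear} and \ref{Errors}, the integral form of \eqref{Lift} is a contraction on the unit ball centred at $\ff^0$. Its fixed point satisfies
\begin{equation}\label{Fixed}
\tn{\ff-\ff^0}_0\le\lambda^{-1/11}.
\end{equation}

Hence $\theta^+=\theta+\vartheta$, with $\vartheta=f\circ X^{-1}$, is a smooth solution on $[0,T]$. It is invariant under $\mathfrak s$, by \Hyp{C} and uniqueness. From \eqref{Sup} we get
$$|f|\le C(a+\bar a),\qquad|\nabla f|\le C(\lambda a+\bar a/r).$$
More generally, each derivative of $f$ costs a factor $\lambda$, and each derivative of $F^{-1}$ costs a factor $G^2\mu$, up to constants depending on the order. These facts and \eqref{Weights} give the three bounds \eqref{Incr}, the first one by interpolation.

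\subsection{Analyticity condition}\label{SecH1}

For $d>0$ let $\mathcal U_d=\{|\im y|<d\mu^{-3/2},\ |e^+\cdot\im y|<d/\lambda\}$. By \eqref{Sup}, the functions $\ff$ and $\mathbf v[\ff]$ extend holomorphically to $|\im\bar y|+|\im s|<c$. Hence, for a small constant $d$, the functions $f$ and $v=Vf$ are holomorphic on $\mathcal U_{3d}$. This set is contained in the tube of \Hyp{H1}. On it, \eqref{Weights} and \eqref{Vel} give
\begin{equation}\label{Tube}
|f|+|v|\le G^C\mu/\lambda,\qquad|e^+\cdot v|\le G^C\lambda^{-11/10}.
\end{equation}
Both bounds are much smaller than the corresponding widths of $\mathcal U_d$. The flow $Y$ of $v$ is therefore holomorphic on $\mathcal U_{d}$ and maps it into $\mathcal U_{2d}$, and $Y-y$ satisfies the same bounds as $v$. Cauchy's inequalities give, on $\mathcal U_{d/2}$,
\begin{equation}\label{FlowY}
|\nabla Y|\le G^C\mu,\qquad|\nabla(e^+\cdot Y)-e^+|\le G^C\lambda^{-1/10}.
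\end{equation}
The new flow is $X^+=X\circ Y$, so that
$$F^+=(F\circ Y)\nabla Y,\qquad P^+=(P+F^{-T}\nabla f)\circ Y,\qquad A^+=\big(A+\nabla(Fv)F^{-1}\big)\circ Y .$$
These functions are bounded by $G^C\mu$ on $\mathcal U_{d/2}$. Since $\det F^+=1$, we also have $|(F^+)^{-1}|\le(G^C\mu)^{n-1}\le\mu^n$. Finally, $\mathcal U_{d/2}$ contains the tube $\{|\im y|+\lambda|e^+\cdot\im y|<\mu^{-2}\}$. This is \Hyp{H1} at the level $\mu$.

Let us deduce \eqref{Centre}. By \eqref{Sup}, \eqref{Fixed} and Lemma \ref{Oper}, we have for real $y$
\begin{align*}
F^{-T}\nabla f&=\lambda\,\partial_s\ff^0|_{s=\Phi}\ \xi+O(\mu^C\lambda^{-1/11}),\\
\nabla(Fv)F^{-1}&=\lambda\,(\K_0\partial_s\ff^0)|_{s=\Phi}\otimes\xi+O(\mu^C\lambda^{-1/11}).
\end{align*}
We must evaluate these expressions, together with $P$ and $A$, at $y=Y(t,0)$. By \eqref{Tube}, at this point $|\bar y|+|\Phi(y)|\le G^C\lambda^{-1/10}$. Replacing $(y,s)$ by $(0,0)$ thus creates an error $O(\mu^C\lambda^{-1/10})$. Since $\lambda\ff^0(t,0,s)=\im(z(t)e^{is})$, we obtain \eqref{Centre}.

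\subsection{Stability condition}\label{SecH2}

The gradient of $\vartheta$ is large in one direction only, so it acts only through the component of the velocity in that direction. This component is controlled by low frequencies and tangential derivatives. On low frequencies, $\vartheta$ is harmless because its amplitude is small.

To make this precise, let $\Xi=(F^{-T}e^+)\circ X^{-1}$ and $\Xi^+=((F^+)^{-T}e^+)\circ(X^+)^{-1}$. The previous subsections give
\begin{equation}\label{Structure}
|\vartheta|+|\K\vartheta|\le G^C\mu/\lambda,\qquad\nabla\vartheta=\chi\,\Xi+O(1),\qquad|\chi|+|\nabla\Xi|+|\nabla^2\theta|\le G^C\mu,
\end{equation}
where $\chi=(\lambda\partial_s\ff|_{s=\Phi})\circ X^{-1}$. Since $(F^+)^T(\Xi\circ X^+)=\nabla(e^+\cdot Y)$, the bound \eqref{FlowY} also gives
\begin{equation}\label{Normals}
|\Xi-\Xi^+|\le\lambda^{-1/11}.
\end{equation}

Let $h$ be as in \Hyp{H2}. Put $k=h\circ(X^+)^{-1}$ and $g=(\partial_th+\cA^+h)\circ(X^+)^{-1}$. Then
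$$\partial_tk+u\cdot\nabla k+\Lambda^\alpha k+\K k\cdot\nabla\theta+\operatorname{div}(k\,\K\vartheta+\vartheta\,\K k)=g .$$
The energy estimate and \eqref{Structure} yield
\begin{equation}\label{E1}
\frac d{dt}\|k\|_{L^2}\le\|g\|_{L^2}+G^C\|k\|_{L^2}+G^C\mu\,\|\Xi\cdot\K k\|_{L^2}.
\end{equation}

Let $\kappa=\lambda^{3/4}$ and $\|k\|_-=\|(1-\kappa^{-2}\Delta)^{-1/2}k\|_{L^2}$. We use three elementary facts. First, if $k=(1-\kappa^{-2}\Delta)k_1$, an integration by parts gives
$$|\langle u\cdot\nabla k,k_1\rangle|=\kappa^{-2}|\langle\nabla k_1,\nabla u\,\nabla k_1\rangle|\le\|\nabla u\|_{L^\infty}\|k\|_-^2 .$$
Second, $\|\phi k\|_-\le C(\|\phi\|_{L^\infty}+\kappa^{-1}\|\nabla\phi\|_{L^\infty})\|k\|_-$, by duality. Third, $\|\operatorname{div}W\|_-\le\kappa\|W\|_{L^2}$. Together with \eqref{Structure} they imply
\begin{equation}\label{E2}
\frac d{dt}\|k\|_-\le\|g\|_{L^2}+G^C\|k\|_-+G^C\mu\lambda^{-1/4}\|k\|_{L^2}.
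\end{equation}

We turn to the last term of \eqref{E1}. Apply the inequality $\|\phi\|_{L^2}\le\|\phi\|_-+\kappa^{-1}\|\nabla\phi\|_{L^2}$ to $\phi=\Xi^+\cdot\K k=(e^+\cdot V^+h)\circ(X^+)^{-1}$. Using \eqref{Normals} twice, we get
$$\|\Xi\cdot\K k\|_{L^2}\le G^C\|k\|_-+C\lambda^{-1/11}\|k\|_{L^2}+\kappa^{-1}\mu^n\|\nabla_y(e^+\cdot V^+h)\|_{L^2}.$$
From now on $\nabla'$ refers to $e^+$. As $V^+h$ is divergence free, we have $|\nabla_y(e^+\cdot V^+h)|\le C|\nabla'V^+h|$. For a unit vector $e'\perp e^+$, the derivative $e'\cdot\nabla_y$ reads $W\cdot\nabla_x$ in Eulerian variables, where $W=(F^+e')\circ(X^+)^{-1}$. Its gradient is
$$(\nabla W)\circ X^+=(e'\cdot\nabla_yF^+)(F^+)^{-1}.$$
This involves only a tangential derivative of $F^+$, so it is bounded by $\mu^C$, by \Hyp{H1} at the level $\mu$. The same bound holds for $\nabla'(F^+)^{-1}$. Calder\'on's commutator theorem \cite{Cal} states that $\|[W\cdot\nabla,\K]\|_{L^2\to L^2}\le C\|\nabla W\|_{L^\infty}$ when the symbol of $\K$ is smooth and homogeneous of degree $0$. Hence $\|\nabla'V^+h\|_{L^2}\le\mu^C(\|\nabla'h\|_{L^2}+\|h\|_{L^2})$, and
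\begin{equation}\label{E3}
\|\Xi\cdot\K k\|_{L^2}\le G^C\|k\|_-+C\lambda^{-1/11}\|k\|_{L^2}+\lambda^{-2/3}\|\nabla'h\|_{L^2}.
\end{equation}

Combining \eqref{E1}, \eqref{E2} and \eqref{E3}, we see that $E=\|k\|_{L^2}+\mu\|k\|_-$ satisfies
$$\dot E\le G^CE+2\mu\|g\|_{L^2}+\lambda^{-1/2}\|\nabla'h\|_{L^2}.$$
Since $G^C\le\mu^{1/40}$, Gr\"onwall's lemma gives \Hyp{H2} at the level $\mu$. Theorem \ref{Insert} is proved.\fin

\section{Proof of Theorem \ref{Main}}\label{SecProof}

We need a sequence of admissible waves which start exponentially small and end large. By the symmetry $\mathfrak s$, the vector $P(t)$ lies in $\Pi$, and the matrices $F(t)$, $A(t)$ and their transposes preserve $\Pi$. We may thus work in $\Pi\simeq\R^2$. With $\nn_\varphi=(\cos\varphi,\sin\varphi)$ and $\nn_\varphi^\perp=\nn_{\varphi+\pi/2}$, hypotheses \Hyp{B} and \Hyp{C} give
$$m(\nn_\varphi)=b(\varphi)\,\nn_\varphi^\perp,\qquad b(\varphi+\pi)=-\overline{b(\varphi)},\qquad\re b\not\equiv0,$$
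where $b$ is analytic. The successive waves will sweep back and forth across an interval of angles $I=(\varphi_1,\varphi_{-1})$. For $\epsilon=\pm1$ we define a stopping angle $\varphi_\epsilon(\mu)$ and an amplitude $Z_\epsilon(\mu)$ as follows.
\begin{itemize}
\item \emph{Even case: $b$ is real.} Let $I$ be a connected component of $\{b>0\}$. Its length is at most $\pi$. Let $\varphi_\epsilon(\mu)$ be the point of $I$ closest to $\varphi_\epsilon$ at which $b=\mu^{-1/20}$. Its distance to $\varphi_\epsilon$ is $o(1)$ and is at least $c\mu^{-1/20}$. Let $Z_\epsilon(\mu)=\mu$.
\item \emph{Mixed case: $\im b\not\equiv0$.} By analyticity we can choose $I$, of length less than $\pi$, such that $\re b>0$ and $\im b\ne0$ on its closure. Let $\varphi_\epsilon(\mu)=\varphi_\epsilon$ and
$$Z_\epsilon(\mu)=\mu+i\,\frac{\mu\re b(\varphi_\epsilon)-\mu^{19/20}}{\im b(\varphi_\epsilon)} .$$
\end{itemize}
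In both cases $\re Z_\epsilon(\mu)=\mu$, $\re\big(Z_\epsilon(\mu)\,b(\varphi_\epsilon(\mu))\big)=\mu^{19/20}$ and $|Z_\epsilon(\mu)|\le C\mu$.

\subsection{Evolution of the waves}

Let $\theta$ be of level $G$ on $[0,T]$, and suppose that $t_0=T-\mu^{-2/5}\ge0$. Given a wave $(e^+,z)$ and a sign $\epsilon$, we write $\xi(t)=|\xi(t)|\nn_{\varphi(t)}$ and
$$Z=\epsilon z|\xi|,\qquad g=\re Z,\qquad\sigma=\re\big(Z\,b(\varphi)\big),\qquad D=g\re b(\varphi)-\sigma=\im Z\,\im b(\varphi).$$
Thus $g$ is the gradient of the new layer and $\sigma$ is its shear. Indeed, \eqref{Centre} reads
\begin{equation}\label{Layer}
P^+=P+\epsilon g\,\nn_\varphi+O(\lambda^{-1/12}),\qquad A^+=A+\epsilon\sigma\,\nn_\varphi^\perp\otimes\nn_\varphi+O(\lambda^{-1/12}).
\end{equation}
The vector $\xi$ solves $\dot\xi=-A^T\xi$. Let $\xi^*$ be the solution of the same equation with $\xi^*(t_0)=\xi(t_0)^\perp$, and define
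$$\varkappa=\frac{\det(\xi,\xi^*)}{|\xi|^2},\qquad S(t)=\int_t^{t_0}\sigma\varkappa\,dt' .$$
We have $\varkappa(t_0)=1$, $G^{-C}\le\varkappa\le G^C$ and $|\dot\varkappa/\varkappa|\le4|A|$.

\begin{Definition}
An admissible wave is \emph{prepared}, with sign $\epsilon$, if the following two conditions hold.
\begin{itemize}
\item[\Hyp{P1}] We have $\varphi(t_0)=\varphi_\epsilon(\mu)$ and $Z(t_0)=Z_\epsilon(\mu)$.
\item[\Hyp{P2}] For every $t\in[0,t_0]$ we have $S(t)\ge-1$, and at least one of the inequalities $D(t)\ge0$, $S(t)\ge\mu G^{-2}$ holds.
\end{itemize}
\end{Definition}
Condition \Hyp{P1} says that the gradient of the layer is much larger than its shear, so the next wave turns slowly while it grows. Condition \Hyp{P2} prevents that wave from having been large at an earlier time.

\begin{Proposition}[Renewal]\label{Renew}
Let $(e^+,z)$ be a prepared wave with sign $\epsilon$ for a solution $\theta$ of level $G$ on $[0,T]$, and let $\theta^+$ be given by Theorem \ref{Insert}. Then there are times
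$$t_0<t_0^+<T^+=t_0^++\lambda^{-2/5}<T$$
and a prepared wave $(e^{++},z^+)$ with sign $-\epsilon$ for the solution $\theta^+$, of level $\mu$ on $[0,T^+]$. Moreover
\begin{equation}\label{Seed}
|z^+(t)|\le\exp(-\mu^{1/40})\qquad\text{for }0\le t\le t_0 .
\end{equation}
\end{Proposition}
{\bf Proof.} Let $N=\mu^{1/20}$ and $\langle p\rangle=(1+p^2)^{1/2}$. We have $|\dot\varphi|+|\dot Z/Z|\le G^C$. Hence, on $[t_0,T]$,
\begin{equation}\label{Frozen}
\varphi=\varphi_\epsilon(\mu)+O(G^C\mu^{-2/5}),\qquad g=(1+o(1))\,\mu,\qquad\sigma=(1+o(1))\,\mu/N .
\end{equation}

\emph{Step 1: the direction.} The vector $\xi^0=\epsilon\xi^*+(\mu^{1/2}+S)\,\xi$ is an exact solution of
$$\dot\xi^0=-(A+\epsilon\sigma\,\nn_\varphi^\perp\otimes\nn_\varphi)^T\xi^0 .$$
Let $\xi^+$ solve $\dot\xi^+=-(A^+)^T\xi^+$ with $\xi^+(t_0)=\xi^0(t_0)$. The propagator of this equation is $F^+(t)^{-T}F^+(t')^T$, which is bounded by $\mu^{2n}$. So \eqref{Layer} gives $|\xi^+-\xi^0|\le\mu^C\lambda^{-1/12}\le\mu^{-10}$ on $[0,T]$. Consequently $\xi^+$ is a positive multiple of $\epsilon\nn_\varphi^\perp+p\,\nn_\varphi$, where
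\begin{equation}\label{Slope}
p=\varkappa^{-1}\big(\mu^{1/2}+S+\epsilon\,\xi^*\cdot\nn_\varphi/|\xi|\big)+O(\mu^{-1}).
\end{equation}
Its angle is $\psi=\varphi+\epsilon\operatorname{arccot}p$, with $\operatorname{arccot}p\in(0,\pi)$. We multiply $\xi^+$ by a positive constant so that $e^{++}=\xi^+(0)$ is a unit vector.

At the level $\mu$, the diffusion term in \eqref{Amp} is at most $(\lambda^Q\mu^n)^\alpha\le G$. So \eqref{Layer} shows that every nonzero solution $z^+$ of that equation satisfies
\begin{equation}\label{Rates}
\frac{\dot z^+}{z^+}=\frac{g\,b(\psi)}{\langle p\rangle}+O(G^C),\qquad\frac d{dt}\log|\xi^+|=-\frac{\sigma p}{\langle p\rangle^2}+O(G^C).
\end{equation}

\emph{Step 2: amplification.} Let $p_0=\mu^{1/2}+S$. On $[t_0,T]$, formulas \eqref{Frozen} and \eqref{Slope} give
\begin{equation}\label{Sweep}
p=p_0+o(1)\langle p_0\rangle,\qquad p_0(t_0)=\mu^{1/2},\qquad\dot p_0=-(1+o(1))\,\mu/N .
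\end{equation}
Thus $\epsilon(\psi-\varphi_\epsilon(\mu))$ is $o(1)$ at the time $t_0$, and is $\pi-O(G^C\mu^{-2/5})$ at the time $t_0+2\mu^{-9/20}$. On the other hand
$$c\le\epsilon\big(\varphi_{-\epsilon}(\lambda)-\varphi_\epsilon(\mu)\big)\le\pi-c/N .$$
Hence there is a first time $t_0^+\in(t_0,t_0+2\mu^{-9/20})$ at which $\psi=\varphi_{-\epsilon}(\lambda)$, and we have $T^+<T$. We choose $z^+$ so that $Z^+=-\epsilon z^+|\xi^+|$ equals $Z_{-\epsilon}(\lambda)$ at $t_0^+$. This gives \Hyp{P1} and $|z^+(t_0^+)|\le C\mu^n\lambda$.

On $[t_0,t_0^+]$ we have $\re b(\psi)>0$. Indeed, by \eqref{Frozen}, the angle $\psi$ stays in $I$ in the even case, and within $o(1)$ of $I$ in the mixed case. Therefore \eqref{Rates} gives
\begin{equation}\label{Mono}
|z^+(t')|\le2|z^+(t)|\qquad\text{for }t_0\le t'\le t\le t_0^+ .
\end{equation}
By \eqref{Sweep}, the angle $\psi$ needs a time at least $cN/\mu$ to cross the middle third of $I$, and the growth rate there is at least $c\mu$. It follows that
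\begin{equation}\label{Gain}
|z^+(t_0)|\le e^{-cN}|z^+(t_0^+)| .
\end{equation}

\emph{Step 3: the past.} Let $t\le t_0$. Since $S\ge-1$, formula \eqref{Slope} gives $p\ge G^{-C}(\mu^{1/2}+S)\ge1$. Using $|\psi-\varphi|\le1/p$ in \eqref{Rates}, we get
$$\frac d{dt}\log|Z^+|\ge\frac D{\langle p\rangle}-\frac{C|Z|}{p^2}-G^C .$$
Admissibility gives $|Z|+|D|\le G^C\mu$, so $|Z|/p^2\le G^C$. By \Hyp{P2}, either $D\ge0$ or $p\ge G^{-C}\mu$. In both cases the right side above is at least $-G^C$. With \eqref{Gain} we obtain
$$|z^+(t)|\le\mu^C\lambda\,e^{G^C-cN}\qquad\text{for }t\le t_0,$$
which implies \eqref{Seed}.

On $[t_0^+,T^+]$ the modulus of $z^+$ changes at most by the factor $\exp(\mu^C\lambda^{-2/5})\le2$. By \eqref{Mono}, we then have $|z^+|\le C\mu^n\lambda$ on $[t_0,T^+]$, an interval of length at most $\mu^{-2/5}$. Together with \eqref{Seed}, this gives $|z^+(t)|\le\mu^{2n}\lambda\exp(-\mu^{1/40}(T^+-t))$ on $[0,T^+]$. So the new wave is admissible.

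\emph{Step 4: condition \Hyp{P2}.} Let $U=Z^+b(\psi)\varkappa^+$, so that $S^+(t)=\int_t^{t_0^+}\re U\,dt'$. By \eqref{Seed} we have $|U|\le1$ on $[0,t_0]$.

In the even case $Z^+$ is real and positive, $D^+=0$, and $U>0$ on $[t_0,t_0^+]$. So \Hyp{P2} holds.

In the mixed case let $b_*=b(\varphi_{-\epsilon})$, $\rho=\mu/\langle p(t_0^+)\rangle$ and $x=\rho\,(t_0^+-t)$. Since the length of $I$ is less than $\pi$, we have $c\mu\le\rho\le\mu$. For $0\le x\le N^{1/2}$, formula \eqref{Sweep} shows that $t\ge t_0$ and that $p$ and $\psi$ vary by $o(1)$. In this range $|A^+|=o(\mu)$, so the time derivatives of $\psi$, $\log|\xi^+|$ and $\log\varkappa^+$ are $o(\mu)$. Hence \eqref{Rates} gives
$$\frac d{dx}\log Z^+=-b_*+o(1),\qquad\frac d{dx}\log U=-b_*+o(1).$$
At $x=0$, condition \Hyp{P1} gives
$$\frac U\lambda=\frac{i|b_*|^2}{\im b_*}+o(1),\qquad\re U>0,\qquad\frac{D^+}\lambda=\re b_*+o(1).$$
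There is therefore a constant $x_1>0$ such that $D^+>0$ and $\frac d{dx}\re U>0$ for $0\le x\le x_1$. In this range $S^+\ge0$ and \Hyp{P2} holds.

For $x\ge N^{1/2}$, the bounds \eqref{Mono} and \eqref{Seed} give $|U|\le1$. So, uniformly for $0\le t\le t_0^+$,
$$\frac\rho\lambda\,S^+(t)=|b_*|^2\int_0^xe^{-x'\re b_*}\,\frac{\sin(x'\im b_*)}{\im b_*}\,dx'+o(1).$$
The integrand is a damped sine whose first arch is positive. The integral is thus positive for all $x>0$ and has a positive limit at infinity. For $x\ge x_1$ we conclude that $S^+\ge c\lambda/\mu\ge\lambda\mu^{-2}$. This is \Hyp{P2} at the level $\mu$.\fin

\subsection{Iteration}

Let $G_0$ be large and $G_{k+1}=G_k^Q$. We start from $\theta^{(0)}=0$, which is of level $G_0$ on $[0,T^{(0)}]$, where $T^{(0)}=G_1^{-2/5}$. The wave with angle $\varphi_1(G_1)$ and amplitude $z^{(0)}(t)=Z_1(G_1)\exp(-G_2^\alpha t)$ is admissible and satisfies \Hyp{P1} at the time $t^{(0)}=0$. Condition \Hyp{P2} reduces to $D(0)\ge0$, which is true. So this wave is prepared.

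We apply Theorem \ref{Insert} and Proposition \ref{Renew} in turn. This gives solutions $\theta^{(k)}$ of level $G_k$ on $[0,T^{(k)}]$, with prepared waves $z^{(k)}$, and times $t^{(k)}=T^{(k)}-G_{k+1}^{-2/5}$ such that
$$t^{(k)}<t^{(k+1)}<T^{(k+1)}<T^{(k)} .$$
Both sequences converge to the same limit $T_*\in(0,G_1^{-2/5})$. Let
$$\vartheta^{(k)}=\theta^{(k+1)}-\theta^{(k)},\qquad\theta=\sum_{k\ge0}\vartheta^{(k)} .$$

By \eqref{Datum} and \eqref{Seed}, for $k\ge1$, each Schwartz seminorm of $\vartheta^{(k)}(0)$ is bounded by a fixed power of $G_k$ times $\exp(-G_k^{1/40})$. Hence $\theta_0=\theta(0)$ belongs to $\mathcal S(\R^n)$. For $t\le T'<T_*$, estimate \eqref{Incr} gives
$$\|\vartheta^{(k)}(t)\|_{H^l}\le C_l\,G_{k+2}^{2l}\exp\big(-G_k^{1/40}(T_*-T')\big).$$
So the exact solutions $\theta^{(k)}$ converge in $\mathcal C([0,T'],H^l)$ for every $l$, and $\theta$ is a smooth solution of \eqref{Eq} on $[0,T_*)$. Again by \eqref{Incr}, we have $\|\theta(t)\|_{\mathcal C^{1/2}}\le\sum_kG_{k+2}^{-1/4}$. This sum and $T_*$ are less than $\varepsilon$ if $G_0$ is large.

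Finally, fix $k$, write $\mu=G_{k+1}$ and $\lambda=G_{k+2}$, and consider the time $t^{(k)}$. By \eqref{Layer} and \Hyp{P1}, there is a point where $|\nabla\theta^{(k+1)}|\ge\mu/2$. By \Hyp{H1}, we have $|\nabla^2\theta^{(k+1)}|\le\mu^C\lambda$ everywhere. So $\theta^{(k+1)}$ varies by at least $\mu\lambda^{-2}/4$ over a distance $\lambda^{-2}$. For $j>k$ we have $t^{(k)}\le t^{(j-1)}$, so that \eqref{Incr} and \eqref{Seed} give
$$\sum_{j>k}\|\vartheta^{(j)}(t^{(k)})\|_{W^{1,\infty}}\le1 .$$
With $\gamma=1-\frac1{4Q}$ we conclude that
$$\|\theta(t^{(k)})\|_{\mathcal C^\gamma}\ge\tfrac18\,\mu\,\lambda^{-2(1-\gamma)}=\tfrac18\,G_{k+1}^{1/2}\longrightarrow+\infty .$$
This ends the proof of Theorem \ref{Main}.\fin

\appendix
\section{The nonlocal operators: proof of Lemma \ref{Oper}}\label{App}

We write the operators as superpositions of kernels with Gaussian decay. We then separate short and long ranges, as in Ewald's summation method.

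\medskip
\emph{Step 1: subordination.} Let $\iota=0$ if $\cK=\K$, and $\iota=\alpha$ if $\cK=\Lambda^\alpha$. We claim that
$$\cK h=\int_0^\infty k_\tau*h\ \frac{d\tau}{\tau^{1+\iota}},\qquad k_\tau=\tau^{-n}k(\cdot/\tau),\qquad\widehat k(0)=0,$$
where $k$ and $\widehat k$ are entire and satisfy, for $Z\in\mathbb C^n$,
\begin{equation}\label{Gauss}
|k(Z)|+|\nabla k(Z)|+|\widehat k(Z)|\le C\exp\big(-c|\re Z|^2+C|\im Z|^2\big).
\end{equation}
For $\Lambda^\alpha$ we take $\widehat k(\xi)=2|\xi|^2e^{-|\xi|^2}/\Gamma(1-\alpha/2)$.

For $\K$ we expand $m=\sum_dY_d$ on the unit sphere, where $Y_d$ is a harmonic polynomial, homogeneous of degree $d$. Real analyticity of $m$ is equivalent to a bound $\sup_{|\xi|=1}|Y_d|\le C\eta^d$ with $\eta<1$, see \cite{Mor}. On a Euclidean space, a real homogeneous polynomial and its polarization have the same norm (Banach's theorem). Hence $|Y_d(Z)|\le C\eta^d(|\re Z|+|\im Z|)^d$. We take
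$$\widehat k(\xi)=2\Big(Y_0|\xi|^2+\sum_{d\ge1}\frac{Y_d(\xi)}{\Gamma(d/2)}\Big)e^{-|\xi|^2},$$
so that $\int_0^\infty\widehat k(\tau\xi)\,d\tau/\tau=m(\xi)$. By Hecke's identity \cite[Chapter IV]{SW}, the inverse Fourier transform of $Y_d(\xi)e^{-|\xi|^2}$ is $(4\pi)^{-n/2}Y_d(ix/2)e^{-|x|^2/4}$. Since $\sum_{d\ge1}(\eta R)^d/\Gamma(d/2)\le Ce^{\eta R^2}$ for $R\ge0$, we get \eqref{Gauss} for $k$ and $\widehat k$. The bound for $\nabla k$ follows from Cauchy's inequalities.

\medskip
\emph{Step 2: freezing the coefficients.} We omit the time variable. For $\zeta\in\mathcal D$ and real $x,y$, let
$$Z_1=X(y+\zeta)-X(y+\zeta-x),\qquad Z_2=F(y+\zeta)x .$$
At $\zeta=0$ these vectors are real, and their length is at least $G^{-n}|x|$. By \Hyp{H1} they move by at most $CG^{-n-1}|x|$ when $\zeta$ ranges over $\mathcal D$, so they stay in a narrow cone around $\R^n$. The same is true of $\xi(y+\zeta)$. Moreover $|Z_1-Z_2|\le G^C\mu|x|^2$. With $E_\tau(x)=\tau^{-n}\exp(-G^{-2n-1}|x|^2/\tau^2)$, the bound \eqref{Gauss} then gives
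\begin{equation}\label{Kern}
|k_\tau(Z_1)|\le G^CE_\tau,\qquad|x|\,|k_\tau(Z_2)|\le G^C\tau E_\tau,\qquad|k_\tau(Z_1)-k_\tau(Z_2)|\le G^C\mu\tau E_\tau .
\end{equation}
For the last inequality we use the mean value theorem if $|Z_1-Z_2|\le G^{-n-1}|x|$. Otherwise $1\le G^C\mu|x|$, and we bound the two terms separately.

For $j\in\mathbb Z$ define
$$I^\zeta_{\tau,j}h(y)=\int_{\R^n}k_\tau(Z_1)\,e^{-ij\Phi(x)}h(y-x)\,dx .$$
This is the holomorphic extension of the translates of $I_{\tau,j}=e^{-ij\Phi}(k_\tau*)_X\,e^{ij\Phi}$. Since $\det F=1$, we have
$$\int_{\R^n}k_\tau(Z_2)e^{-ij\Phi(x)}dx=\widehat k\big(\tau j\lambda\,\xi(y+\zeta)\big),$$
first for real $\zeta$ and then on $\mathcal D$ by analytic continuation. For $\omega=\omega_t$ we have $\omega(y)\le e^{2|x|/r}\omega(y-x)$, and therefore
$$\|\omega(h(\cdot-x)-h)\|\le(|x|/r)\,e^{2|x|/r}\|\omega\nabla_{\bar y}h\| .$$
The same holds for $\omega=1$ without the exponential factor. Now \eqref{Kern} and Minkowski's inequality give
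\begin{equation}\label{Freeze}
\big\|\omega\big(I^\zeta_{\tau,j}h-\widehat k(\tau j\lambda\,\xi(\cdot+\zeta))\,h\big)\big\|\le G^C\,\frac\tau r\sum_{|\beta|\le1}\|\omega\,\partial^\beta h\|,
\end{equation}
uniformly in $j$. This holds for all $\tau$ if $\omega=1$. If $\omega=\omega_t$, it holds for $\tau\le\tau_0=\lambda^{-1/4}$, because then $\int E_\tau e^{2|x|/r}dx\le G^C$.

\medskip
\emph{Step 3: proof of 1).} We integrate $I^\zeta_{\tau,0}$ against $\tau^{-1-\iota}d\tau$. For $\tau\le r$ we use \eqref{Freeze} and $\widehat k(0)=0$. For $r\le\tau\le1$ we use the first bound in \eqref{Kern}. These two ranges contribute a size $G^Cr^{-\alpha}\log(1/r)$, and $r^{-\alpha}\log(1/r)\le G$.

For $\tau\ge1$, the integral at $\zeta=0$ is a bounded Fourier multiplier conjugated by $X$. Changing $\zeta$ moves $Z_1$ by at most $1$. So \eqref{Gauss} and Schur's test, applied in Eulerian variables, give $\|I^\zeta_{\tau,0}-I^0_{\tau,0}\|_{L^2\to L^2}\le C/\tau$. This is integrable against $d\tau/\tau$, and 1) follows.

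\medskip
\emph{Step 4: proof of 2).} The assertion on $\cK_0$ holds because $\xi(y+\zeta)$ stays in a narrow cone, where $|\widehat\cK(j\lambda\xi)|\le G^C|j|^\alpha$. On the mode $j\ne0$ we define
$$\cK_1=\int_0^{\tau_0}\big(I_{\tau,j}-\widehat k(\tau j\lambda\xi)\big)\frac{d\tau}{\tau^{1+\iota}}-\int_{\tau_0}^\infty\widehat k(\tau j\lambda\xi)\frac{d\tau}{\tau^{1+\iota}} .$$
By \eqref{Freeze}, the first integral has size $G^Cr^{-1}\tau_0^{1-\alpha}\le\frac12\lambda^{-1/5}$. By \eqref{Gauss}, the second has size at most $e^{-\lambda}$. Parseval's identity in $s$ gives the claim on $\cK_1$.

What remains is
$$\cK_2\tilde h=\sum_{j\ne0}\int_{\tau_0}^\infty(k_\tau*)_X\big(e^{ij\Phi}h_j\big)\frac{d\tau}{\tau^{1+\iota}} .$$
Let $\zeta_j=i\operatorname{sgn}(j)\,\mu^{-2}e^+$. This vector belongs to $\mathcal D$, and $|\zeta_j|/r=o(1)$. Taylor's formula and the weight $\omega_t$ therefore give $\|h_j(\cdot+\zeta_j)\|_{L^1(d\bar y)}\le C[\tilde h]_{0,\omega_t}$. Shifting the contour by $\zeta_j$, we get
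$$(k_\tau*)_X\big(e^{ij\Phi}h_j\big)(y+\zeta)=e^{-|j|\lambda\mu^{-2}}\int_{\R^n}k_\tau\big(X(y+\zeta)-X(y'+\zeta_j)\big)e^{ij\Phi(y')}h_j(y'+\zeta_j)\,dy' .$$
The argument of $k_\tau$ differs from $X(y)-X(y')$ by at most $1$. By \eqref{Gauss}, the norm of this kernel in $L^2(dy)$ is at most $C\tau^{-n/2}e^{C/\tau^2}$. Integrating over $\tau\ge\tau_0$ and summing over $j$, we find
$$\|(\cK_2\tilde h)(\cdot+\zeta)\|\le C\exp\big(C\lambda^{1/2}-\lambda\mu^{-2}\big)[\tilde h]_{0,\omega_t}\le\lambda^{-1}[\tilde h]_{0,\omega_t}.$$
The formulas show that $\cK_0,\cK_1,\cK_2$ preserve real functions and depend continuously on time. Lemma \ref{Oper} is proved.\fin

\end{document}
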